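\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\dist}{\operatorname{dist}}

\title[Infinite-time blow-up rates for the critical NLS]{Infinite-time blow-up rates of threshold solutions to the three-dimensional energy-critical Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

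\begin{document}

\begin{abstract}
We study global radial solutions of the focusing quintic Schr\"odinger equation in $\R^3$ that stay close to the ground states, and we determine the scale $\lambda(t)$ and the phase of the bubble from the initial data. For localized data the solution must blow up in infinite time, and $t\lambda(t)$ has a finite limit. For data with a tail $|x|^{-\gamma}$ we obtain, with explicit constants, the rates that Fila and King predicted for the heat equation. The proof shows that the bubble acts on the rest of the solution as a resonant point interaction. We also prove that the regime $\lambda(t)\sim C/t$, $C>0$, occurs for smooth compactly supported data. On an explicit open set of localized radial data it is the only alternative to scattering and finite-time blow-up.
\end{abstract}

\maketitle

\section{Introduction}

The focusing energy-critical Schr\"odinger equation
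\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u+3|u|^4u=0,\qquad u(0)=u_0\in\dot H^1(\R^3),
\end{equation}
is a basic model for the competition between dispersion and concentration. The factor $3$ is a normalization. The energy $E(u)=\frac12\int(|\nabla u|^2-|u|^6)$ is conserved, and the radial ground states are
\[
W_q(x)=\frac{q}{(|q|^4+|x|^2)^{1/2}},\qquad q=\lambda^{1/2}e^{i\theta}\in\C\setminus\{0\}.
\]
They all have the energy of $W=W_1$. A solution can therefore remain near this family while its length scale $\lambda$ tends to zero or to infinity.

Kenig and Merle \cite{KM} classified radial solutions with $E<E(W)$, and Su and Zhao \cite{SZ} recently removed the symmetry from the scattering statement. Duyckaerts and Merle \cite{DM} treated $E=E(W)$. Slightly above this level, Nakanishi and Roy \cite{NR} proved that a radial $H^1$ solution scatters, blows up in finite time, or is trapped near the ground states. They left the dynamics of trapped solutions open. Several special trapped solutions are known. Ortoleva and Perelman \cite{OP} constructed global ones with $\lambda(t)=t^{-\nu}$ for small $|\nu|$, following the work of Donninger and Krieger \cite{DK} on the wave equation. Schmid \cite{S} obtained a continuum of finite-time rates, and Kim \cite{K1} obtained quantized finite-time rates from smooth data. These works start from a prescribed rate and build a solution. They do not determine the rate chosen by a given datum.

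For the energy-critical heat equation in $\R^3$, Fila and King \cite{FK} predicted how this choice is made. A threshold solution whose datum decays like $|x|^{-\gamma}$ should have amplitude of order $t^{(\gamma-1)/2}$ if $\gamma<2$, $t^{1/2}/\log t$ if $\gamma=2$, and $t^{1/2}$ if $\gamma>2$. Del Pino, Musso and Wei \cite{dPMW} constructed solutions with these rates for $\gamma>1$. For the $2$-equivariant harmonic map heat flow, Gustafson, Nakanishi and Tsai \cite{GNT} expressed the scale through the tail of the datum.

In this paper we prove the Fila--King law for \eqref{eq:nls}. It holds for every global trapped radial solution with the corresponding decay (Theorem~\ref{thm:rates}). For localized data it reads
\[
u(t)=W_{q(t)}+e^{it\Delta}u_++o_{\dot H^1}(1),\qquad t^{1/2}q(t)\longrightarrow c\in\C .
\]
So for such data the global trapped solutions of \cite{NR} all blow up in infinite time, with amplitude at least of order $t^{1/2}$ (Corollary~\ref{cor:tri}). We then show that near a ground state truncated far from its core by a generic cutoff, the threshold between scattering and finite-time blow-up consists of global solutions with $c\neq0$ (Theorem~\ref{thm:threshold}). As far as we know, infinite-time blow-up for \eqref{eq:nls} from Schwartz data had not been obtained before.

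The mechanism is the zero-energy resonance of the linearized operator. A concentrated resonant potential behaves like a point interaction \cite{AGHH}. For moving potentials in the wave equation, Li, Hu and Liu \cite{LHL} proved this by freezing the Birman--Schwinger operator in time and splitting off the resonant amplitude. We use the same splitting, with amplitude $q(t)$. Their bounds rest on positivity of the wave kernel, which is not available here, and we have no control of the scale in advance. We use instead a smoothing estimate of Kato--Yajima type \cite{KY} that does not depend on the scale, and a compactness argument with a linear Liouville theorem, in the spirit of Martel and Merle \cite{MM}. The use of Wiener's lemma in the time variable goes back to Beceanu \cite{B}.

Section~\ref{sec:form} states the assumptions and introduces the modulation parameter. Section~\ref{sec:decay} proves local decay of the remainder. The point-interaction law and the rates are derived in Section~\ref{sec:rates}, and threshold solutions are studied in Section~\ref{sec:threshold}. Section~\ref{sec:concl} lists what remains open.

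\section{Problem formulation}\label{sec:form}

All functions are radial, $r=|x|$, and $\|\cdot\|_p$ is the norm of $L^p((0,\infty),dr)$. We recall that
\[
\|f\|_2+\|r^{1/2}f\|_\infty\lesssim\|f\|_{\dot H^1}=\sqrt{4\pi}\,\|(rf)'\|_2 .
\]
Let $u\in C([0,T_+);\dot H^1)$ be the maximal solution of \eqref{eq:nls}. It lies in $L^4_tL^\infty_x$ on compact time intervals, and its $L^{10}_{t,x}$ norm is infinite if $T_+<\infty$; see \cite{CKSTT,KM}. Let $\cW=\{W_q:q\ne0\}$. We work under two assumptions.
\begin{enumerate}
\item (Trapping) There is $t_0\in[0,T_+)$ such that $\dist_{\dot H^1}(u(t),\cW)\le\delta$ on $[t_0,T_+)$. Here $\delta\le\delta_0$, and $\delta_0$ is a small absolute constant.
\item (Decay) $\jb x^\sigma\nabla u_0\in L^2(\R^3)$ for some $\sigma\in(0,1]$.
\end{enumerate}
The norm in (2) need not be small. Implicit constants are absolute in Sections~\ref{sec:form} and~\ref{sec:decay}, and $C_\sigma$ depends only on $\sigma$.

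\medskip
\noindent\textbf{Problem.} Given $u_0$ such that $T_+=\infty$ and (1) holds, find the behavior of the scale and the phase of $u(t)$ as $t\to\infty$.

\subsection{The modulated bubble}
The function $w=ru$ solves
\[
iw_t+w_{rr}+N(w)=0,\qquad w(t,0)=0,\qquad N(w)=3r^{-4}|w|^4w .
\]
Put $\lambda=|q|^2$, $y=r/\lambda$, $Q(y)=y/\jb y$, and $Q_q=rW_q=qQ(y)$. Let $\Phi_q(r)$ be the derivative of $Q_q(r)$ in $q$, and let $\cV_q=N'(Q_q)$. Both are real-linear maps of $\C$. For $q=1$ we omit the subscript:
\[
\Phi\beta=Z\operatorname{Re}\beta+iQ\operatorname{Im}\beta,\qquad Z=\frac{r(r^2-1)}{\jb r^3},\qquad \cV z=\frac{9z+6\bar z}{\jb r^4}.
\]
We have $\Phi''+\cV\Phi=0$, and
\begin{equation}\label{eq:symbols}
|\partial_r^j(\Phi_q-1)|\lesssim\lambda^{-j}\jb y^{-2-j},\qquad
|\partial_r^j\cV_q|\lesssim\lambda^{-2-j}\jb y^{-4-j}\qquad(0\le j\le3).
\end{equation}

Fix a nonzero $\chi\in C_c^\infty(2,3)$ with $\chi\ge0$. Since $\int\chi Z>0$ and $\int\chi Q>0$, the implicit function theorem and the symmetries give a $C^1$ function $q$ on $[t_0,T_+)$ such that
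\begin{equation}\label{eq:orth}
u=W_{q}+\ve,\qquad \|\ve\|_{\dot H^1}\lesssim\delta,\qquad\int_0^\infty\chi(r/\lambda)\,r\ve\,dr=0 .
\end{equation}
If $\|u(t)-W_{q'}\|_{\dot H^1}$ is small, it also bounds $|q(t)/q'-1|$ up to a constant. We set $q(t)=q(t_0)$ for $t<t_0$. After rescaling, we assume $t_0\le1$ and $\lambda(t_0)\le1$.

\subsection{The equation for the remainder}
The function $\psi=r\ve$ satisfies
\begin{equation}\label{eq:psi}
i\psi_t+\psi_{rr}=F-i\dot q,\qquad F=-i(\Phi_q-1)\dot q-\cV_q\psi-\cN,
\end{equation}
where $\cN=N(w)-N(Q_q)-\cV_q\psi$. We measure it by
\[
X(t)=\|\ve_r\|_2,\qquad g(t)=\ve(t,0),\qquad a(t)=\lambda^{-1}\|\jb y^{-3/2}\ve\|_2,
\]
and we put $m(t)=|g|+\|F\|_1$. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
X\simeq\|(\psi_r-g)/r\|_2,\qquad \|F\|_2\le2\|rF_r\|_2 .
\end{equation}

\begin{lemma}\label{lem:basic}
On $[0,T_+)$, the functions $X$, $\|F\|_2$ and $\|rF_r\|_2$ are locally in $L^2$, and $m$ is locally in $L^4$. For $t\ge t_0$,
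\begin{gather}
|\ve|\lesssim(r+\lambda)^{1/2}X,\qquad\|\ve\|_\infty^2\lesssim\delta X,\qquad a\lesssim\min(X,\delta/\lambda),\label{eq:b1}\\
|q||\dot q|\lesssim a,\qquad|(\lambda^2)'|\lesssim\delta,\label{eq:b2}\\
\|\cN\|_2+\|r\cN_r\|_2\lesssim\delta X,\qquad\|F\|_2\lesssim a+\delta X,\qquad\|rF_r\|_2\lesssim X,\label{eq:b3}\\
m\lesssim(\delta X)^{1/2},\qquad m\lesssim|q|X+\int_0^\infty|\psi||\ve|^4dr.\label{eq:b4}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:orth}, a weighted mean of $\ve$ over $(2\lambda,3\lambda)$ vanishes. This gives the first bound in \eqref{eq:b1}. The others follow from it, from $\|\ve\|_2\lesssim\delta$, and from $\|\ve\|_\infty^2\le2\|\ve\|_2X$.

On $(2\lambda,3\lambda)$ we have $|N(w)-N(Q_q)|\lesssim\lambda^{-2}|\psi|$. Differentiating the last identity in \eqref{eq:orth} therefore gives
\[
\lambda|\dot q|\lesssim\Big(\lambda^{-2}+\frac{|\dot q|}{|q|}\Big)\int_{2\lambda}^{3\lambda}|\psi|\,dr\lesssim\lambda^{1/2}a+\delta\lambda|\dot q|,
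\]
which proves \eqref{eq:b2}.

Since $r|\partial_rW_q|\le|W_q|\le r^{-1/2}$ and $|\ve|\lesssim\delta r^{-1/2}$,
\[
|\cN|+|r\cN_r|\lesssim r|W_q|^3|\ve|^2+\delta^2|\ve|^3+\delta|\ve_r| .
\]
The norm $\|rW_q^3\|_2$ does not depend on $q$. Hence the right side has $L^2$ norm $\lesssim\|\ve\|_\infty^2+\delta X\lesssim\delta X$. With \eqref{eq:symbols}, this proves \eqref{eq:b3}. Next,
\[
m\lesssim|g|+\lambda^{1/2}a+\int\lambda^{-1}\jb y^{-3}|\ve|\,dr+\int|\psi||\ve|^4dr .
\]
The first three terms are $\lesssim\min(\|\ve\|_\infty,|q|X)$, and the last is $\lesssim\delta^4\|\ve\|_\infty$. This is \eqref{eq:b4}.

Finally, $|u|^4u$ is locally in $L^1_t\dot H^1$. By Duhamel's formula and the free estimate \eqref{eq:free} below, $\|u_r\|_2$ is locally in $L^2_t$. The computations above, with $u$ in place of $\ve$, give
\[
\|N(w)\|_2+\|r\partial_rN(w)\|_2\lesssim\|u\|_{\dot H^1}^4\|u_r\|_2,\qquad\|N(w)\|_1\lesssim\|u\|_{\dot H^1}^4\|u\|_\infty .
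\]
The first assertion follows.
\end{proof}

\section{Local decay of the remainder}\label{sec:decay}

Our aim is to show that $\jb t^\kappa X\in L^2$ for some $\kappa>0$. Lemma~\ref{lem:linear} bounds $X$ by the weaker quantity $a$. Lemma~\ref{lem:key} bounds $a$ by a small multiple of $X$ and an incident field.

Let $U(t)=e^{it\partial_r^2}$, acting on odd functions of $r\in\R$. On even functions the free group has the kernel
\[
K(t,r,r')=(\pi it)^{-1/2}e^{i(r^2+r'^2)/4t}\cos\frac{rr'}{2t},\qquad t>0,\quad r,r'\ge0 .
\]
We write $\hat f(\tau)=\int e^{i\tau t}f(t)\,dt$. For $\operatorname{Im}\tau\ge0$ let $k=\sqrt\tau$ lie in the closed first quadrant. The Dirichlet resolvent $(-\partial_r^2-\tau)^{-1}$ has the kernel
\[
G_k(r,r')=k^{-1}\sin(kr_<)e^{ikr_>},\qquad r_<=\min(r,r'),\quad r_>=\max(r,r').
\]

Let $I_0=[0,1)$ and $I_j=[2^{j-1},2^j)$ for $j\ge1$. Put $\kappa=\min(\kappa_0,\sigma/4)$, where the absolute constant $\kappa_0\le1/8$ is fixed in the next proof. For an integer $J\ge0$, define the weight $\omega=\omega_j=2^{\kappa\min(j,J)}$ on $I_j$. All estimates are uniform in $J$.

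\begin{lemma}\label{lem:linear}
Let $T<\infty$, let $F,rF_r\in L^2((0,T)\times(0,\infty))$, and let $p\in L^2(0,T)$. Let $\psi$ solve $i\psi_t+\psi_{rr}=F-ip$ with $\psi(t,0)=0$, and define $X$ and $g$ from $\ve=\psi/r$. Then
\begin{align*}
\|\omega X\|_{L^2(0,T)}+\|p1_{(0,T)}\|_{\dot H^{-1/4}}
&\le C_\sigma\|\jb r^\sigma\psi_r(0)\|_2+C\|\omega F\|_{L^2_{t,r}}^{1/4}\|\omega rF_r\|_{L^2_{t,r}}^{3/4}\\
&\quad+C\Big(\int_0^T\omega^2|p||g|\,dt\Big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\cH=\dot H^{1/4}(\R)\subset L^4(\R)$. Indicators of intervals are uniformly bounded multipliers on $\cH$ \cite{St}. Let $\Lambda=\partial_t^{1/2}$ be the multiplier $e^{-i\pi/4}k$. Then $\operatorname{Re}\jb{\Lambda h,h}\simeq\|h\|_\cH^2$, and away from $0$ the kernel of $\Lambda$ is a multiple of $t_+^{-3/2}$. If $h_j$ is supported in $I_j$, then
\[
\|h_j\|_{L^1}\lesssim2^{3j/4}\|h_j\|_\cH,\qquad\|h_j\|_{L^2}\lesssim2^{j/4}\|h_j\|_\cH .
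\]
Hence, for $\tilde h_l$ supported in $I_l$,
\begin{equation}\label{eq:lambda}
|\jb{\Lambda \tilde h_l,h_j}|\lesssim2^{-3|j-l|/4}\|\tilde h_l\|_\cH\|h_j\|_\cH .
\end{equation}
For $h$ supported in $[0,\infty)$ it follows that
\begin{equation}\label{eq:loc}
\|h\|_\cH^2\simeq\sum_j\|1_{I_j}h\|_\cH^2 .
\end{equation}
Indeed, $\lesssim$ is given by \eqref{eq:lambda}. For the converse, bound $\|1_{I_j}h\|_\cH$ by the Gagliardo seminorm of $h$ on $I_j$ plus $2^{-j/4}\|h\|_{L^2(I_j)}$, and use Hardy's inequality $\|t^{-1/4}h\|_{L^2}\lesssim\|h\|_\cH$. By scaling we also have
\begin{equation}\label{eq:symb}
\|1_{I_j}h\|_\cH\lesssim2^{j/4}\sup_{I_j}\big(|h|+2^j|h'|\big).
\end{equation}

Extend $F$ and $p$ by zero. Write $\psi=\psi^0+\psi^1+\psi^2$, where the three parts are generated by the datum, by $F$ and by $p$. Denote their norms and traces by $X^i$ and $g^i$, and put $[\psi]_j=\|X\|_{L^2(I_j)}+\|1_{I_j}g\|_\cH$. The Fourier bounds below are uniform in $\operatorname{Im}\tau>0$, so Plancherel's theorem applies in the limit $\operatorname{Im}\tau\downarrow0$.

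\smallskip\noindent\textbf{Step 1. The datum.}
We have $\psi^0_r=\int_0^\infty e^{-ik^2t}\cos(kr)b(k)\,dk$ with $\|b\|_2\simeq\|\psi_r(0)\|_2$. Since $\|(\cos kr-1)/r\|_2\simeq k^{1/2}$, Plancherel's theorem in $t$ gives
\begin{equation}\label{eq:free}
\|X^0\|_{L^2(\R)}+\|g^0\|_\cH\lesssim\|\psi_r(0)\|_2 .
\end{equation}
Suppose that $\zeta=\psi_r(0)$ is supported where $r^2\in I_l$, and let $t\in I_j$ with $j\ge l+2$. The formula for $K$ yields
\[
|\psi^0_r-g^0|\lesssim t^{-1/2}\min(1,r^2/t)\|\zeta\|_1,\qquad|g^0|+t|\dot g^0|\lesssim t^{-1/2}\|\zeta\|_1 .
\]
Since $\|\zeta\|_1\le2^{l/4}\|\zeta\|_2$, we get $[\psi^0]_j\lesssim2^{-(j-l)_+/4}\|\zeta\|_2$ for all $j$. We split a general datum into such pieces. As $2\kappa<\sigma$,
\begin{equation}\label{eq:s1}
\big\|\omega_j[\psi^0]_j\big\|_{\ell^2}\le C_\sigma\|\jb r^\sigma\psi_r(0)\|_2 .
\end{equation}

\smallskip\noindent\textbf{Step 2. The source $F$.}
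Here $\hat\psi^1=-G_k\hat F$. We claim that
\begin{equation}\label{eq:res}
\|(\hat\psi^1_r-\hat g^1)/r\|_2+|k|^{1/2}|\hat g^1|\lesssim\|\hat F\|_2^{1/2}\|r\hat F_r\|_2^{1/2}.
\end{equation}
By scaling, take $|k|=1$. Then $|\partial_rG_k|\le1$, and $\partial_rG_k$ is the $r'$-derivative of $(ik)^{-1}\cos(kr_<)e^{ikr_>}$, which is also bounded by $1$. Integrating by parts on $r'>R$, we find
\[
\|\hat\psi^1_r\|_\infty\le R^{1/2}\|\hat F\|_2+2R^{-1/2}\|r\hat F_r\|_2 .
\]
Optimizing in $R$ handles $\hat g^1$ and the region $r>1$. On $(0,1)$ we use Hardy's inequality, $\hat\psi^1_{rr}=\hat F-\tau\hat\psi^1$, and \eqref{eq:hardy}. This proves \eqref{eq:res}.

Now let $F$ be supported in $t\in I_l$, and let $j\ge l+2$. We claim that
\begin{equation}\label{eq:off}
[\psi^1]_j\lesssim2^{-(j-l)/2}\|rF_r\|_{L^2_{t,r}} .
\end{equation}
Hardy's inequality in $\R^3$, applied to $e^{-i|x|^2/4s}e^{is\Delta}f$, gives
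\[
\big\||x|^{-1}e^{is\Delta}f\big\|_{L^2(\R^3)}\le|s|^{-1}\big\||x|f\big\|_{L^2(\R^3)} .
\]
With $f=\nabla(F/r)$ and Duhamel's formula, this bounds $X^1$ as claimed. The trace is
\[
g^1(t)=-i\int_{I_l}(\pi i(t-s))^{-1/2}\int_0^\infty\big(e^{ir^2/4(t-s)}-1\big)F_r(s,r)\,dr\,ds .
\]
Put $R=2^{j/2}$. By \eqref{eq:free} and Minkowski's inequality, the part $e^{ir^2/4(t-s)}1_{r>R}$ of the bracket contributes $\lesssim R^{-1}2^{l/2}\|rF_r\|_{L^2_{t,r}}$. The rest of the bracket is $O(\min(1,r^2/R^2))$, and so is $2^j$ times its $t$-derivative. Also
\[
\int_0^\infty\min(1,r^2/R^2)|F_r|\,dr\lesssim R^{-1/2}\|rF_r\|_2 .
\]
So \eqref{eq:symb} gives the same bound for this part, and \eqref{eq:off} follows.

By causality $[\psi^1]_j=0$ for $j<l$. For $j\ge l$, the geometric mean of the bounds \eqref{eq:res} and \eqref{eq:off} is $2^{-(j-l)/4}\|F\|^{1/4}\|rF_r\|^{3/4}$. For general $F$, the inequalities of Young and H\"older then give
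\begin{equation}\label{eq:s2}
\big\|\omega_j[\psi^1]_j\big\|_{\ell^2}\lesssim\|\omega F\|_{L^2_{t,r}}^{1/4}\|\omega rF_r\|_{L^2_{t,r}}^{3/4}.
\end{equation}

\smallskip\noindent\textbf{Step 3. The source $p$.}
We have $\hat\psi^2=-i\hat p(1-e^{ikr})/\tau$. Thus
\[
\hat\psi^2_r=e^{ikr}\hat g^2,\qquad\Lambda g^2=-e^{-i\pi/4}p,\qquad\|g^2\|_\cH=\|p\|_{\dot H^{-1/4}}<\infty .
\]
Consider the contribution of $h=1_{I_l}g^2$ to $X^2$. Its $L^2$ norm is $\lesssim\|h\|_\cH$, because $\|(e^{ikr}-1)/r\|_2\lesssim|k|^{1/2}$. The multiplier $e^{ikr}$ is bounded by $1$, and its kernel is $O(rt_+^{-3/2})$. On $I_j$ with $j\ge l+2$, we use the kernel for $r<2^{j/2}$ and the multiplier for $r>2^{j/2}$. This gives the bound
\[
2^{-3j/4}\|h\|_{L^1}+2^{-j/4}\|h\|_{L^2}\lesssim2^{-(j-l)/4}\|h\|_\cH .
\]
Therefore $\|\omega X^2\|_{L^2}+\|p\|_{\dot H^{-1/4}}\lesssim\|\omega g^2\|_\cH$.

We have $|\omega_j/\omega_l-1|\le\kappa|j-l|2^{|j-l|/8}$. If $\kappa_0$ is small, \eqref{eq:lambda} and \eqref{eq:loc} imply
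\[
\operatorname{Re}\jb{\Lambda g^2,\omega^2g^2}\gtrsim\|\omega g^2\|_\cH^2,\qquad|\jb{\Lambda g^2,\omega^2h}|\lesssim\|\omega g^2\|_\cH\|\omega h\|_\cH
\]
for all $h\in\cH$ supported in $[0,\infty)$. Take $h=1_{t>0}(g^0+g^1)=g-g^2$. Then
\[
\|\omega g^2\|_\cH^2\lesssim\|\omega g^2\|_\cH\|\omega h\|_\cH+\int_0^T\omega^2|p||g|\,dt .
\]
Together with \eqref{eq:s1} and \eqref{eq:s2}, this proves the lemma.
\end{proof}

We turn to the frozen linearized problem. The absence of nonzero embedded eigenvalues was proved by Kim \cite{K2}; see \cite{CGP} for one-dimensional solitons. We include a short proof of the radial statement that we need.

\begin{lemma}\label{lem:spec}
Let $k>0$ and $f_1,f_2\in\jb r^2L^2(0,\infty)$. If
\[
f_1=G_k\big[\jb r^{-4}(9f_1+6f_2)\big],\qquad f_2=G_{ik}\big[\jb r^{-4}(6f_1+9f_2)\big],
\]
then $f_1=f_2=0$.
\end{lemma}

\begin{proof}
The two sources are integrable. Hence $f_1=ce^{ikr}+o(1)$ and $f_2=o(1)$ at infinity, and these relations may be differentiated once. The flux $\operatorname{Im}(\bar f_1f_1'+\bar f_2f_2')$ is constant and vanishes at $r=0$, so $c=0$. By Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL}, the solutions of the differential system that tend to zero are the multiples of one real solution $e^{-kr}((0,1)+o(1))$. Suppose that $(f_1,f_2)$ is this solution.

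Put $r=\tan(x/2)$, $f=(f_1+f_2)/\jb r$ and $h=(f_2-f_1)/\jb r$. For $0\le x<\pi$,
\[
f_{xx}+4f=Mh,\qquad h_{xx}+h=Mf,\qquad M=k^2\jb r^4/4 .
\]
Both functions vanish to infinite order at $\pi$, so
\[
f(x)=\frac12\int_x^\pi\sin2(s-x)\,Mh\,ds,\qquad h(x)=\int_x^\pi\sin(s-x)\,Mf\,ds .
\]
Since $h(0)=0$ and $h>0$ near $\pi$, there is a largest zero $x_0\in[0,\pi)$ of $h$. By Fubini's theorem,
\[
0=2h(x_0)=\int_{x_0}^\pi MhP\,ds,\qquad P(s)=\int_{x_0}^s\sin(x-x_0)\sin2(s-x)\,M(x)\,dx .
\]
Let $\ell=s-x_0\in(0,\pi)$. If $\ell\le\pi/2$, then clearly $P(s)>0$. If $\ell>\pi/2$, then $\sin2(s-x)$ has the sign of $M(x)-M(s-\pi/2)$, since $M$ is increasing. Therefore
\[
\frac{P(s)}{M(s-\pi/2)}\ge\int_0^\ell\sin x\,\sin2(\ell-x)\,dx=\frac23\sin\ell\,(1-\cos\ell)>0 .
\]
Thus $\int_{x_0}^\pi MhP\,ds>0$, a contradiction.
\end{proof}

We express the absence of incoming waves by test functions. For $\Psi\in C_c^\infty(\R\times(0,\infty))$, set
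\[
\Xi(t)=-i\int_t^\infty U(s-t)\Psi(s)\,ds,\qquad\Theta(t,r)=\int_0^r\Xi_t(t,r')\,dr' .
\]
Then $(-i\partial_t+\partial_r^2)\Xi=\Psi$, and
\begin{equation}\label{eq:theta}
|\Theta(t,r)|\le C_\Psi r^2\jb t^{-5/2},\qquad\int_\R\Theta(t,r)\,dt=0 .
\end{equation}
The second relation holds because $\Xi\to0$ as $t\to\pm\infty$. The first needs proof only for large negative $t$. There $\Xi(t)=U(|t|)\phi$ with an odd Schwartz function $\phi$, so
\[
\Theta=-i\int_0^\infty\big(K(|t|,r,r')-K(|t|,0,r')\big)\phi'(r')\,dr' .
\]
Replacing the cosine in $K$ by $1$ makes an error $O(r^2|t|^{-5/2})$. What remains is a multiple of $|t|^{-1/2}(e^{ir^2/4|t|}-1)\int_0^\infty e^{ir'^2/4|t|}\phi'\,dr'$. The integral is $O(|t|^{-1})$, since $\int_0^\infty\phi'=0$.

Let $\cE$ be the Hilbert space of functions on $(0,\infty)$ with norm $(|f(0)|^2+\|f'\|_2^2)^{1/2}$.

\begin{lemma}\label{lem:liouville}
Let $z=r\ve_*(t,r)+\Phi\beta(t)$ solve $iz_t+z_{rr}+\cV z=0$ on $\R\times(0,\infty)$. Suppose that
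\[
\sup_{\ell\ge1}\frac1\ell\int_{-\ell}^\ell\big(\|\ve_*\|_\cE+|\dot\beta|\big)\,dt<\infty,
\]
and that for all $\Psi$,
\begin{equation}\label{eq:out}
\iint z\Psi_t\,dr\,dt=\iint(\cV z)_r\Theta\,dr\,dt .
\end{equation}
Then $z=\Phi\beta_0$ for a constant $\beta_0\in\C$.
\end{lemma}

\begin{proof}
For real $\phi\in C_c^\infty(\R)$, let $Y=\phi'*z$, with convolution in $t$, and $\mathbf Y=\jb r^{-2}(Y,\bar Y)^{\mathsf T}$. By Hardy's inequality,
\begin{equation}\label{eq:growth}
\int_{-\ell}^\ell\|\mathbf Y\|_2\,dt=O(\ell)\qquad(\ell\ge1).
\end{equation}
The kernel of $U(t)$ is $O(rr'|t|^{-3/2})$, so $\jb r^{-2}U(t)\jb r^{-2}$ has norm $O(\jb t^{-3/2})$ on $L^2$. The right side of \eqref{eq:out} equals $-\iint\cV z\,\Xi_t$. Take $\Psi(s,r)=\phi(t-s)\phi_1(r)$ with $\phi_1$ arbitrary. Fubini's theorem, and an integration by parts in $s$ in the term containing $\beta$, give
\[
Y(t)=i\int_{-\infty}^tU(t-s)\cV Y(s)\,ds .
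\]
Thus $\mathbf Y=\mathbf K*\mathbf Y$, where $\|\mathbf K(t)\|\lesssim\jb t^{-3/2}$. For $\tau=k^2>0$,
\[
\hat{\mathbf K}(\tau)=\jb r^{-2}\begin{pmatrix}G_k&0\\0&G_{ik}\end{pmatrix}\jb r^{-2}\begin{pmatrix}9&6\\6&9\end{pmatrix}.
\]
For $\tau<0$, one conjugates and exchanges the components.

These operators are Hilbert--Schmidt, so $I-\hat{\mathbf K}(\tau)$ is invertible for $\tau\neq0$ by Lemma~\ref{lem:spec}. Each derivative in $k$ costs a factor $\jb{r_>}$, and $\jb r^{5/4-2}\in L^2$. Hence $\hat{\mathbf K}$ is of class $C^{1,1/4}$ away from $0$. If $\hat\eta\in C_c^\infty(\R\setminus\{0\})$, then $\hat\eta(I-\hat{\mathbf K})^{-1}$ is the transform of a kernel of norm $O(\jb t^{-5/4})$. By \eqref{eq:growth} we may convolve $\mathbf Y-\mathbf K*\mathbf Y=0$ with this kernel, and we get $\eta*\mathbf Y=0$. So $\mathbf Y$ is a polynomial in $t$, and it is constant by \eqref{eq:growth}.

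As $\phi$ is arbitrary, $z=z_0+tz_1$ with $z_0,z_1\in r\cE$. The equation gives $z_1''+\cV z_1=0$, so $z_1=\Phi\beta_1$. It also gives $z_0''=-\cV z_0-iz_1$, which tends to $-i\beta_1$ at infinity. Since $z_0=O(r^{3/2})$, we have $\beta_1=0$. Then $z_0=\Phi\beta_0$.
\end{proof}

We return to the nonlinear solution. The \emph{incident field} $\psi^{\rm in}$ equals $\psi$ on $[0,t_0]$, and for $t>t_0$ it solves
\[
i\psi^{\rm in}_t+\psi^{\rm in}_{rr}=-\cN,\qquad\psi^{\rm in}(t,0)=0 .
\]
Let $X^{\rm in}=\|\partial_r(\psi^{\rm in}/r)\|_2$, and put
\[
\cM f(t)=|f(t)|+\sup_{\ell>0}\Big(\frac1{2\ell}\int_{t-\ell}^{t+\ell}|f|^{3/2}\Big)^{2/3}.
\]

\begin{lemma}\label{lem:key}
For every $\eta>0$ there is $L\ge1$, depending only on $\eta$, with the following property. Let $\delta\le1/L$ and $I=[t_0,T)$ with $T\le T_+$. If $[t-L\lambda(t)^2,t+L\lambda(t)^2]\subset I$, then
\[
a(t)\le\eta\,\cM(1_IX)(t)+L\,\cM(1_IX^{\rm in})(t).
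\]
\end{lemma}

\begin{proof}
Otherwise there is a counterexample for each $L=n$. By time translation, scaling and phase rotation, we may assume that the inequality fails at $t=0$ and that $q_n(0)=1$. The intervals $I^n$ then contain $[-n,n]$. Let $q_n^-$ be the value of $q_n$ at the left endpoint of $I^n$. To the left of $I^n$ we redefine $q_n=q_n^-$ and $\psi_n=0$. Constants in this proof may depend on $\eta$ and $\Psi$.

Put $\nu_n=a_n(0)>0$ and $\beta_n=(q_n-1)/\nu_n$. Then
\begin{equation}\label{eq:contra}
\cM(1_{I^n}X_n)(0)\le\nu_n/\eta,\qquad\cM(1_{I^n}X_n^{\rm in})(0)\le\nu_n/n .
\end{equation}
By \eqref{eq:b2}, $\lambda_n(t)^2\lesssim\jb t$ and $|q_n(t)^2-1|\le C\nu_n|t|$. Treating separately the cases $C\nu_n|t|\le\frac12$ and $C\nu_n|t|>\frac12$, we obtain $|\beta_n(t)|\lesssim|t|$. Since $\nu_n\lesssim1/n$, we have $q_n\to1$ locally uniformly.

\smallskip\noindent\textbf{Step 1. The limit.}
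By \eqref{eq:b1}, \eqref{eq:b2} and \eqref{eq:contra}, we may pass to a subsequence such that $\beta_n\to\beta$ locally uniformly, $\dot\beta_n\rightharpoonup\dot\beta$ in $L^{3/2}_{\rm loc}$, and $\ve_n/\nu_n\rightharpoonup\ve_*$ in $L^{3/2}_{\rm loc}(\R;\cE)$. The limits satisfy the growth condition of Lemma~\ref{lem:liouville}. The functions $z_n=(w_n-Q)/\nu_n$ converge weakly to $z=r\ve_*+\Phi\beta$. Since $\cN_n/\nu_n\to0$ by \eqref{eq:b3}, $z$ solves the linearized equation.

For $\phi\in C_c^\infty(0,\infty)$, the equation bounds $\frac d{dt}\int\phi z_n\,dr$ in $L^{3/2}_{\rm loc}$. Hence $z$ is weakly continuous in $t$, and $z_n(0)\to z(0)$ as distributions. The sequence $\ve_n(0)/\nu_n$ is bounded in $\cE$ and has norm $1$ in $L^2(\jb r^{-3}dr)$. The embedding of the first space into the second is compact. Therefore
\begin{equation}\label{eq:nonzero}
z(0)\ne0,\qquad\int\chi z(0)\,dr=0 .
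\end{equation}

\smallskip\noindent\textbf{Step 2. There are no incoming waves.}
The function $w_n-Q_{q_n^-}-\psi_n^{\rm in}$ vanishes at the left endpoint of $I^n$. Its image under $i\partial_t+\partial_r^2$ is $-[N(Q_{q_n})-N(Q_{q_n^-})+\cV_{q_n}\psi_n]$. We test this against $\Xi_t$ and integrate by parts in $r$. Since $\int\Theta\,dt=0$, we may replace $q_n^-$ by $1$. For large $n$ this gives
\begin{equation}\label{eq:tested}
\iint\Big(z_n-\frac{\psi_n^{\rm in}}{\nu_n}\Big)\Psi_t=\frac1{\nu_n}\iint\partial_r\big[N(Q_{q_n})-N(Q)+\cV_{q_n}\psi_n\big]\Theta .
\end{equation}
The equation for $\psi_n^{\rm in}$ and \eqref{eq:hardy} bound $|\iint\psi_n^{\rm in}\Psi_t|$ by the integral of $X_n^{\rm in}+\|\cN_n\|_2$ over a fixed time interval. This is $o(\nu_n)$ by \eqref{eq:b3} and \eqref{eq:contra}.

Recall that $N(Q_q)=-Q_q''$. By \eqref{eq:symbols}, $\int r^2|\Phi_q'''|\,dr\lesssim1$ for all $q$. Hence, using also \eqref{eq:b1},
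\[
\int r^2\big|\partial_r[N(Q_q)-N(Q)]\big|\,dr\lesssim|q-1|,\qquad\int r^2|\partial_r(\cV_q\psi)|\,dr\lesssim\lambda^{3/2}X .
\]
By \eqref{eq:theta}, the time integrand on the right of \eqref{eq:tested} is
\[
\lesssim\jb t^{-3/2}+\jb t^{-7/4}1_{I^n}X_n/\nu_n .
\]
Its tails are uniformly small by \eqref{eq:contra}. On bounded time intervals we use the convergence from Step~1. So \eqref{eq:tested} becomes \eqref{eq:out} in the limit.

Lemma~\ref{lem:liouville} now gives $z=\Phi\beta_0$. This contradicts \eqref{eq:nonzero}, because $\int\chi\Phi\,dr$ is invertible.
\end{proof}

Define
\[
\cD=\delta+\|\jb r^\sigma\psi_r(0)\|_2+\|rF_r\|_{L^2((0,t_0)\times(0,\infty))}.
\]
It is finite by assumption (2), Hardy's inequality and Lemma~\ref{lem:basic}.

\begin{theorem}\label{thm:decay}
Under assumptions {\rm(1)} and {\rm(2)},
\begin{equation}\label{eq:decay}
\|\jb t^\kappa X\|_{L^2(t_0,T_+)}\le C_\sigma\cD .
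\end{equation}
If $T_+<\infty$, then $q(t)\to0$ as $t\to T_+$. If $T_+=\infty$, there is $u_+\in\dot H^1$ such that
\begin{equation}\label{eq:scat}
\|u(t)-W_{q(t)}-e^{it\Delta}u_+\|_{\dot H^1}\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{proof}
Write $\|f\|_\omega=\|\omega f\|_{L^2(t_0,T)}$.

\smallskip\noindent\textbf{Step 1. The unweighted bound.}
Let $T<T_+$, so that $\|X\|_\omega<\infty$. We apply Lemma~\ref{lem:linear} to \eqref{eq:psi}. By Lemma~\ref{lem:basic}, $|\dot q||g|\lesssim aX$ and
\[
\|X\|_\omega\le C_\sigma\cD+C(\cD+\|a\|_\omega+\delta\|X\|_\omega)^{1/4}(\cD+\|X\|_\omega)^{3/4}+C\|a\|_\omega^{1/2}\|X\|_\omega^{1/2}.
\]
We use Young's inequality, and we also apply Lemma~\ref{lem:linear} to $\psi^{\rm in}$ with $p=0$. For small $\delta$ we obtain
\begin{equation}\label{eq:loop}
\|X\|_\omega\le C_\sigma\cD+C_1\|a\|_\omega,\qquad\|X^{\rm in}\|_\omega\le C_\sigma\cD+C_1\delta\|X\|_\omega,
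\end{equation}
with $C_1$ absolute. By monotone convergence, \eqref{eq:loop} also holds for $T=T_+$.

Since $2\kappa\le1/4$, the weights $\omega(|t|)^2$ lie uniformly in the Muckenhoupt class $A_{4/3}$. So $\cM$ is bounded on $L^2(\omega^2dt)$ by an absolute constant $C_2$ \cite{Mu}. Take $\eta=1/(4C_1C_2)$ in Lemma~\ref{lem:key}, and then take $\delta_0$ so that $L\delta_0$ is small. It follows from \eqref{eq:loop} that, whenever $\|X\|_\omega<\infty$,
\begin{equation}\label{eq:ends}
\|X\|_\omega\le C_\sigma\cD+2C_1\|1_Ba\|_\omega .
\end{equation}
Here $B$ is the set of $t\in I$ at which the interval in Lemma~\ref{lem:key} is not contained in $I$.

For $T<T_+$, \eqref{eq:b2} shows that $B$ lies in the two intervals $|t-t'|\le2L\lambda(t')^2$ with $t'\in\{t_0,T\}$. On each of them $\lambda(t)\simeq\lambda(t')$. As $a\lesssim\delta/\lambda$, we have $\int_Ba^2\lesssim L\delta^2$. Taking $\omega=1$ and $T\to T_+$, we get $\|X\|_{L^2(t_0,T_+)}\le C_\sigma\cD$.

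\smallskip\noindent\textbf{Step 2. The weighted bound.}
Suppose that $T_+<\infty$. By \eqref{eq:b2}, $\lambda$ has a limit at $T_+$. If it were positive, then \eqref{eq:b1} and Step~1 would give $u\in L^4_tL^\infty_x\cap L^\infty_tL^6_x\subset L^{10}_{t,x}$, which is impossible. Thus $q\to0$ and $\lambda(t)^2\lesssim\delta(T_+-t)$.

So, whether $T_+$ is finite or not, for $T=T_+$ the set $B$ lies in the interval around $t_0$. There $\omega\lesssim L$. Each weight $\omega$ is bounded, so $\|X\|_\omega<\infty$ by Step~1. Now \eqref{eq:ends} gives $\|X\|_\omega\le C_\sigma\cD$, and \eqref{eq:decay} follows as $J\to\infty$.

\smallskip\noindent\textbf{Step 3. The radiation.}
Let $T_+=\infty$. By Step~1 and Lemma~\ref{lem:linear}, $rF_r\in L^2_{t,r}$ and $\dot q\in\dot H^{-1/4}$. For an odd Schwartz function $\phi$, let $\psi^0=U(t)\phi$, with trace $g^0$. Then \eqref{eq:psi} gives
\[
\frac d{dt}\int\psi_r\overline{\psi^0_r}\,dr=-i\int F_r\overline{(\psi^0_r-g^0)}\,dr-\dot q\,\overline{g^0}.
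\]
By \eqref{eq:free} and duality,
\[
\|e^{-it_2\Delta}\ve(t_2)-e^{-it_1\Delta}\ve(t_1)\|_{\dot H^1}\lesssim\|1_{(t_1,t_2)}rF_r\|_{L^2_{t,r}}+\|1_{(t_1,t_2)}\dot q\|_{\dot H^{-1/4}} .
\]
Indicators of intervals are uniformly bounded on $\dot H^{-1/4}$, and $C_c^\infty$ is dense there. So the right side tends to $0$ as $t_1\to\infty$, which proves \eqref{eq:scat}.
\end{proof}

\section{Derivation of the concentration rates}\label{sec:rates}

Put $v=q+\psi=ru-(Q_q-q)$. By \eqref{eq:psi},
\[
iv_t+v_{rr}=F\quad(r>0),\qquad v(t,0)=q(t),\qquad v_r(t,0)=g(t),
\]
where the last relation holds in the sense of \eqref{eq:hardy}. The even extension of $v$ thus has the source $F+2g\delta_{r=0}$. Let $v^0$ be the free evolution of the even extension of $v(0)$. Duhamel's formula gives
\begin{equation}\label{eq:response}
v(t,r)=v^0(t,r)-i\int_0^t\Big[K(t-s,r,0)g(s)+\int_0^\infty K(t-s,r,r')F(s,r')\,dr'\Big]ds .
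\end{equation}
The function $v^0/r$ is the linear flow in $\R^3$ with a resonant point interaction at the origin, and $v^0(t,0)$ is its charge. At $r=0$, \eqref{eq:response} compares $q(t)$ with this charge. In particular,
\begin{equation}\label{eq:d}
d(t):=\|v(t)-v^0(t)\|_\infty\le\int_0^t(t-s)^{-1/2}m(s)\,ds,
\end{equation}
and $d$ is locally bounded because $m$ is locally in $L^4$.

\begin{lemma}\label{lem:gron}
Let $\rho>0$ be such that $\jb t^{1/2}\rho(t)$ is nondecreasing and
\begin{equation}\label{eq:rho}
|v^0(t,r)|\le\rho(t)\big(1+r^2/\jb t\big)^{1/4}.
\end{equation}
Put $S(t)=1+\sup_{s\le t}d(s)/\rho(s)$. For $t_0\le t_1\le t<T_+$ and $0<\ell\le1$,
\[
\int_{t_1}^t\frac{m(s)\,ds}{(t-s)^{1/2}}\le C_\sigma\cD\Big[\ell^{1/4}\jb t^{-1}+\jb{t_1}^{-\kappa/8}\big(\log\tfrac2\ell\big)^{1/2}S(t)\rho(t)\Big].
\]
\end{lemma}

\begin{proof}
Both $|q|$ and $|\psi|/(1+r^2/\jb t)^{1/4}$ are $\lesssim S\rho$. Also
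\[
\int|\ve|^4dr\lesssim\delta^3X,\qquad\int r^{1/2}|\ve|^4dr\lesssim\delta^3\|\ve\|_\infty .
\]
So \eqref{eq:b4} and \eqref{eq:decay} give, on $[t_0,T_+)$,
\begin{equation}\label{eq:mb}
m\lesssim S\rho\,b,\qquad b=X+\jb t^{-1/4}(\delta X)^{1/2},\qquad\|\jb t^{\kappa/4}b\|_{L^2}+\|m\|_{L^4}\le C_\sigma\cD .
\end{equation}
Let $t_2=\max(t_1,t-\ell\jb t^{-4})$. On $(t_2,t)$ we use the $L^4$ bound, which gives the first term. On $(t_1,t_2)$ we use $\rho(s)\le\rho(t)\jb t^{1/2}\jb s^{-1/2}$, the Cauchy--Schwarz inequality, and
\[
\jb t\int_{t_1}^{t_2}\frac{\jb s^{-1-\kappa/2}}{t-s}\,ds\le C_\sigma\Big(\jb{t_1}^{-\kappa/2}+\jb t^{-\kappa/2}\log\frac{2\jb t}\ell\Big)\le C_\sigma\jb{t_1}^{-\kappa/4}\log\frac2\ell .
\]
This gives the second term.
\end{proof}

We say that $u_0$ has a \emph{tail of order} $\gamma\in(\frac12,2]$ if, as $r\to\infty$,
\begin{equation}\label{eq:tail}
r^\gamma u_0(r)\longrightarrow A\in\C\setminus\{0\},\qquad\partial_ru_0=O(r^{-\gamma-1}).
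\end{equation}
Such a datum satisfies assumption (2). The restriction $\gamma>\frac12$ is forced by $u_0\in\dot H^1$.

\begin{theorem}\label{thm:rates}
Let $u$ be a global radial solution of \eqref{eq:nls} satisfying {\rm(1)} and {\rm(2)}. Then \eqref{eq:scat} holds, and $q=\lambda^{1/2}e^{i\theta}$ behaves as follows when $t\to\infty$.
\begin{enumerate}
\item[(a)] If $|x|^{-1}u_0\in L^1(\R^3)$, then $t^{1/2}q(t)$ converges to some $c\in\C$.
\item[(b)] If \eqref{eq:tail} holds with $\gamma=2$, then $q(t)\sim A(4\pi it)^{-1/2}\log t$.
\item[(c)] If \eqref{eq:tail} holds with $\frac12<\gamma<2$, then
\[
q(t)\sim\frac A{\sqrt\pi}\,\Gamma\Big(1-\frac\gamma2\Big)(4it)^{(1-\gamma)/2}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The statement is invariant under scaling, so we keep the normalization of Section~\ref{sec:form}. Constants may now depend on $u$.

\smallskip\noindent\textbf{Step 1. The linear flow.}
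We claim that $v^0(t,0)$ has the stated behavior, and that \eqref{eq:rho} holds with
\[
\rho=C\jb t^{-1/2},\qquad\rho=C\jb t^{-1/2}\log(2+t),\qquad\rho=C\jb t^{(1-\gamma)/2}
\]
in the three cases. The datum $v_0=v(0)$ is continuous, $v_0'\in L^2$, and $v_0=ru_0+O(\jb r^{-2})$. On the line we have the elementary bounds
\begin{equation}\label{eq:1d}
\begin{gathered}
\|e^{it\partial_r^2}f\|_\infty\lesssim\min\big(t^{-1/2}\|f\|_1,\ \|f\|_1^{1/3}\|f'\|_2^{2/3}\big),\\
\|e^{it\partial_r^2}f-f\|_\infty\lesssim t^{1/4}\|f'\|_2 .
\end{gathered}
\end{equation}
In case (a), $v_0\in L^1$. So \eqref{eq:rho} holds, and $t^{1/2}v^0(t,0)\to(\pi i)^{-1/2}\int_0^\infty v_0$.

In the other cases, \eqref{eq:1d} gives \eqref{eq:rho} for bounded $t$. For large $t$, split $v_0$ by a smooth cutoff at $r\simeq R\sqrt t$, where $R\ge1$. The outer part vanishes at $r=0$ and is $O(r^{1-\gamma})$. By \eqref{eq:1d}, the flow changes it by $O(R^{1/2-\gamma}t^{(1-\gamma)/2})$. We estimate the inner part by its $L^1$ norm. With $R=1$ this proves \eqref{eq:rho}. For $\gamma=2$ it also gives $v^0(t,0)\sim\frac12A(\pi it)^{-1/2}\log t$. For $\gamma<2$, apply dominated convergence to the inner part and then let $R\to\infty$. The result is
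\[
t^{(\gamma-1)/2}v^0(t,0)\longrightarrow\frac A{\sqrt{\pi i}}\int_0^\infty e^{is^2/4}s^{1-\gamma}ds=\frac A{\sqrt\pi}\,\Gamma\Big(1-\frac\gamma2\Big)(4i)^{(1-\gamma)/2}.
\]

\smallskip\noindent\textbf{Step 2. Data with a tail.}
By \eqref{eq:d} and Lemma~\ref{lem:gron} with $\ell=1$, in all three cases
\[
\frac{d(t)}{\rho(t)}\le\frac{C(t_1)}{\jb t^{1/2}\rho(t)}+C\jb{t_1}^{-\kappa/8}S(t),\qquad t\ge t_1,
\]
where the second constant does not depend on $t_1$. Taking $t_1$ large shows that $S$ is bounded. In cases (b) and (c), $\jb t^{1/2}\rho(t)\to\infty$. Letting $t\to\infty$ and then $t_1\to\infty$, we get $d=o(\rho)$. Since $|q(t)-v^0(t,0)|\le d(t)$, this proves (b) and (c).

\smallskip\noindent\textbf{Step 3. Localized data.}
In case (a), \eqref{eq:mb} and the bound on $S$ give $m\in L^1(0,\infty)$. Take $r=0$ in \eqref{eq:response}. By Lemma~\ref{lem:gron} with $t_1=t/2$, the integral over $(t/2,t)$ is $o(t^{-1/2})$. On $(0,t/2)$ we use dominated convergence. Thus
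\[
t^{1/2}q(t)\longrightarrow\frac1{\sqrt{\pi i}}\Big[\int_0^\infty v_0\,dr-i\int_0^\infty\Big(g+\int_0^\infty F\,dr\Big)dt\Big].\qedhere
\]
\end{proof}

Since $e^{it\Delta}u_+\to0$ in $L^6(\R^3)$, \eqref{eq:scat} determines $q$ up to a factor $1+o(1)$. The rates therefore do not depend on the choice of $\chi$. For the same reason, $\liminf_{t\to\infty}|q(t)|\,\|u(t)\|_\infty\ge1$.

We now recall the theorem of Nakanishi and Roy \cite[Theorem~1.1]{NR}, with the set $\cX_\epsilon$ defined in its proof. There are absolute constants $c_*,C_*>0$ such that the following holds for all small $\epsilon>0$. The set of radial $f\in\dot H^1$ with $E(f)<E(W)+\epsilon^2$ has a relatively closed subset $\cX_\epsilon$, with
\[
\dist(f,\cW)\le c_*\epsilon\ \Longrightarrow\ f\in\cX_\epsilon\ \Longrightarrow\ \dist(f,\cW)\le C_*\epsilon .
\]
The complement of $\cX_\epsilon$ carries a continuous sign function. For each solution, the times at which $u(t)\in\cX_\epsilon$ form an interval, possibly empty. If the sign of $u(t)$ is $+1$ near $T_+$, then $u$ scatters. If it is $-1$ near $T_+$ and $u_0\in L^2(\R^3)$, then $T_+<\infty$.

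Taking $C_*\epsilon\le\delta_0$ and applying Theorem~\ref{thm:rates}(a), we obtain the following.

\begin{corollary}\label{cor:tri}
There is an absolute $\epsilon>0$ with the following property. Let $u_0$ be radial, with $\jb xu_0,\jb x\nabla u_0\in L^2(\R^3)$ and $E(u_0)<E(W)+\epsilon^2$. Then $u$ scatters, or blows up in finite time, or blows up in infinite time. In the last case \eqref{eq:scat} holds, $t\lambda(t)$ has a finite limit, and $\liminf_{t\to\infty}t^{-1/2}\|u(t)\|_\infty>0$.
\end{corollary}

\section{Threshold solutions}\label{sec:threshold}

We now show that the last case occurs, with $c\ne0$. For an even Schwartz function $\varphi:\R\to\C$ with $\varphi(0)=1$, put $\varphi^0(t)=(e^{it\partial_r^2}\varphi)(0)$. We call $\varphi$ \emph{admissible} if
\[
\int_0^\infty\varphi\,dr\ne0\qquad\text{and}\qquad\varphi^0(t)\ne0\quad\text{for all }t\ge0 .
\]
Equivalently, $|\varphi^0(t)|\gtrsim\jb t^{-1/2}$. The Gaussian $e^{-r^2}$ is admissible, with $\varphi^0=(1+4it)^{-1/2}$. Admissibility is an open condition by \eqref{eq:1d}, so some admissible functions have compact support. It is also dense, since $(\varphi+ze^{-r^2})/(1+z)$ is admissible for almost every $z\in\C$.

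\begin{theorem}\label{thm:threshold}
Let $\varphi$ be admissible. There are $\mu_0,B,C>0$ such that the following holds. Let $0<\mu<\mu_0$, and let $h$ be radial with
\[
\|\jb xh\|_{L^2(\R^3)}+\|\jb x\nabla h\|_{L^2(\R^3)}<\mu^2 .
\]
Consider the data $u_0=\alpha(\varphi W_\mu+h)$ with $\alpha>0$. Then $(0,\infty)$ is the disjoint union of two open sets $A_+\supset(0,1-B\mu]$ and $A_-\supset[1+B\mu,\infty)$ and a nonempty compact set $A_0$, such that:
\begin{enumerate}
\item[(a)] for $\alpha\in A_+$ the solution scatters;
\item[(b)] for $\alpha\in A_-$ it blows up in finite time;
\item[(c)] for $\alpha\in A_0$ it is global, \eqref{eq:scat} holds, and
\begin{equation}\label{eq:track}
|q(t)-\mu\varphi^0(t)|\le C\mu^{4/3}\jb t^{-1/2}\qquad(t\ge0).
\end{equation}
Moreover $t^{1/2}q(t)\to c\ne0$, so $\lambda(t)\sim|c|^2/t$ and the phase converges.
\end{enumerate}
\end{theorem}

\begin{proof}
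Constants may depend on $\varphi$. Put $f=\varphi W_\mu+h$. Since $|Q_\mu|\le\mu$ and $|Q_\mu'|=\mu^{-1}\jb{r/\mu^2}^{-3}$, we have $\|f-W_\mu\|_{\dot H^1}\lesssim\mu$.

\smallskip\noindent\textbf{Step 1. The three sets.}
Let $\mathcal K(u)=\int(|\nabla u|^2-3|u|^6)$. For $\alpha=1\pm B\mu$, expansion at $W_\mu$ gives
\begin{align*}
E(\alpha f)-E(W)&=-2B^2\mu^2\|W\|_{\dot H^1}^2+O(B\mu^2+B^3\mu^3),\\
\mathcal K(\alpha f)&=\mp4B\mu\|W\|_{\dot H^1}^2+O(\mu+B^2\mu^2).
\end{align*}
Fix $B$ large and then $\mu_0$ small, so that the first terms dominate. The function $\alpha\frac d{d\alpha}E(\alpha f)=\mathcal K(\alpha f)$ changes sign once. Hence, for $|\alpha-1|\ge B\mu$, we have $E(\alpha f)<E(W)$, and $\mathcal K(\alpha f)$ has the sign of $1-\alpha$. By \cite{KM}, radial $H^1$ data with $E<E(W)$ scatter if $\mathcal K>0$ and blow up in finite time if $\mathcal K<0$. We put these values of $\alpha$ in $A_+$ and $A_-$ accordingly.

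For $|\alpha-1|\le2B\mu$ we have $\alpha f\in\cX_\epsilon$, where $\epsilon$ is a large multiple of $\mu$. A solution that leaves $\cX_\epsilon$ never returns, so it has a definite sign. We put $\alpha$ in $A_\pm$ according to this sign. The two rules agree where both apply, since they predict the same behavior. Leaving $\cX_\epsilon$ with a given sign is an open condition, by continuous dependence on the data. Let $A_0$ consist of those $\alpha$ in this range for which the solution stays in $\cX_\epsilon$ on $[0,T_+)$.

\smallskip\noindent\textbf{Step 2. Solutions that stay.}
Let $\alpha\in A_0$. Then (1) and (2) hold with $t_0=0$, $\sigma=1$ and $\delta=O(\mu)$, and $|q(0)-\mu|\lesssim\mu^2$. We have
\begin{align*}
\psi_r(0)&=\alpha\varphi'Q_\mu+(\alpha\varphi-1)Q_\mu'+(Q_\mu-Q_{q(0)})'+\alpha(rh)',\\
v(0)-\alpha\mu\varphi&=\alpha\varphi(Q_\mu-\mu)-(Q_{q(0)}-q(0))+\alpha rh .
\end{align*}
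The first line and \eqref{eq:symbols} give $\cD\lesssim\mu$. The function in the second line has $L^1$ norm $O(\mu^2)$, and its derivative has $L^2$ norm $O(\mu)$. By \eqref{eq:1d},
\[
\|v^0(t)-\alpha\mu e^{it\partial_r^2}\varphi\|_\infty\lesssim\mu^{4/3}\jb t^{-1/2}.
\]
So \eqref{eq:rho} holds with $\rho=C\mu\jb t^{-1/2}$. Lemma~\ref{lem:gron} with $t_1=0$ and $\ell=\mu^4$ gives
\[
S(t)-1\lesssim\mu+\mu|\log\mu|^{1/2}S(t).
\]
Hence $d(t)\lesssim\mu^2|\log\mu|^{1/2}\jb t^{-1/2}$, and \eqref{eq:track} holds on $[0,T_+)$.

By admissibility, $|q(t)|\gtrsim\mu\jb t^{-1/2}$ when $\mu_0$ is small. Theorem~\ref{thm:decay} then shows that $T_+=\infty$. By Theorem~\ref{thm:rates}(a), $t^{1/2}q(t)$ converges, and its limit is not zero.

\smallskip\noindent\textbf{Step 3. Existence.}
By Step~2, solutions with $\alpha\in A_0$ are global and do not scatter. Thus $A_0\subset(1-B\mu,1+B\mu)$, and the three sets are disjoint and cover $(0,\infty)$. Every $\alpha\in A_\pm$ with $|\alpha-1|\le2B\mu$ leaves $\cX_\epsilon$, so $A_\pm$ are open. They are nonempty and $(0,\infty)$ is connected. Hence $A_0$ is nonempty and compact.
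\end{proof}

\begin{remark}
Cases {\rm(b)} and {\rm(c)} of Theorem~\ref{thm:rates} occur for every $\gamma\in(\frac12,2]$. Take a smooth even $\varphi$ with $\varphi(0)=1$ such that $\varphi/r$ has a tail of order $\gamma$. After adding a multiple of the Gaussian and normalizing as above, $\varphi^0$ has no zeros. Step~2 then applies with a small $\sigma$ and $\rho\simeq\mu|\varphi^0|$, and it shows that solutions staying in $\cX_\epsilon$ are global. They have $E\ge E(W)$ by \eqref{eq:scat}. So the solutions with $\alpha=1\pm B\mu$ leave $\cX_\epsilon$. They do so with opposite signs, because below $E(W)$ the sign of \cite{NR} equals the conserved sign of $\mathcal K$. By connectedness, some intermediate solution stays.
\end{remark}

\section{Conclusion}\label{sec:concl}

For radial solutions of \eqref{eq:nls} trapped near the ground states, the parameter $\lambda^{1/2}e^{i\theta}$ follows the charge of a linear flow with a resonant point interaction. This yields the Fila--King rates with exact constants for data with a tail, and it forces infinite-time blow-up for global trapped solutions with localized data. Near generic truncations of the ground state, the threshold rate is exactly $\lambda\sim C/t$.

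Two questions are not settled here. The limit $c$ in Theorem~\ref{thm:rates}(a) is allowed to vanish. We have shown $c\neq0$ only for the data of Theorem~\ref{thm:threshold}, and we have not classified the faster rates that $c=0$ would give. Also, the proof uses radial symmetry throughout. Without it the point interaction moves, and its trajectory has to be determined together with $q$.

\end{document}
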